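\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,euscript}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{\bf Theorem}
\newtheorem{lem}[thm]{\bf Lemma}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\eS}{{\EuScript S}}
\newcommand{\om}{\omega}
\newcommand{\sa}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\vse}{\hfill$\blacksquare$\medskip}
\newcommand{\prf}{\noindent{\bf Proof: }}

\title{Smoothness can replace analyticity in Hochman's theorem: the exact threshold.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Exponential separation excludes dimension drop for systems of similarities (Hochman) and of analytic maps (Rapaport) on the line. Whether analyticity can be weakened to smoothness was left open. We show that $C^\infty$ suffices, and we find how many derivatives are needed. Let $R$ be the largest contraction ratio on the attractor, and let distinct compositions of length $n$ differ by $R^{\kappa n}$ somewhere on the attractor. For $C^r$ systems with $r>\kappa$ there is no dimension drop. For every $r<\kappa$ there are $C^r$ systems whose expected dimension is $1$ and whose true dimension is arbitrarily small.
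\end{abstract}

\subsection{Introduction}

Let $\eS=\{S_i\}_{i\in I}$, $2\le\#I<\infty$, be a system of maps of a compact interval $J$ into itself, of class $C^r$ with $r>1$, such that $0<|S_i'|<1$. Let $K$ be its attractor and $s$ its conformal dimension. Put
$$R=\max_{i\in I,\ x\in K}|S_i'(x)|,\qquad
\Delta_n=\min_{u\ne v\in I^n}\ \max_{x\in K}|S_u(x)-S_v(x)| .$$
The system is {\em exponentially separated} if for some $c>0$ we have $\Delta_n\ge c^n$ for infinitely many $n$. This paper is devoted to the following result.

\begin{thm}\label{main}
Let $r>1$ and $\kappa>0$ be real numbers.\\
1. Let $\kappa<r$. If $\eS$ is of class $C^r$ and $\Delta_n\ge R^{\kappa n}$ for infinitely many $n$, then $\dim_HK=\min\{1,s\}$, and each self-conformal measure $\mu$ with positive weights, entropy $h$ and Lyapunov exponent $\chi$ has $\dim\mu=\min\{1,h/\chi\}$.\\
2. In particular, both formulas hold for every exponentially separated system of class $C^\infty$.\\
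3. Let $\kappa>r$ and $\ep>0$. There is a system of class $C^r$ with $\Delta_n\ge R^{\kappa n}$ for all large $n$, for which $s>1/\ep$ and $\dim_HK<\ep$.
\end{thm}

The two formulas were proved under exponential separation by Hochman \cite{Ho} for similarities, by Hochman and Solomyak \cite{HS} for M\"obius maps, and by Rapaport \cite{Ra} for real analytic maps. Rapaport singled out the relaxation of the hypotheses of Hochman's theorem as an important problem, and explained that his proof does not reach the class $C^\infty$. The same limitation is stressed in \cite{BKT}. The subsequent works \cite{BKT,FR,Ka} stay with analytic or holomorphic maps. The recent proofs of the exact overlaps conjecture \cite{OA,KK} concern similarities. For overlapping systems which are merely smooth, the formulas have been obtained for almost all parameters in transversal families, see \cite{SSU} and \cite[Chapter 14]{BSS}.

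So one has to ask how much smoothness Hochman's theorem requires. Theorem \ref{main} answers this, leaving aside only the boundary case $\kappa=r$. The point is that $\Delta_n$ contains a maximum over $x$. We know that two compositions differ {\em somewhere}, while elsewhere they may cross or touch to a high order. This is much less than a lower bound valid at every point. We show that $r$ derivatives turn ``somewhere'' into ``at most points'' if $r>\kappa$, and may fail to do so if $r<\kappa$.

Our method comes from the paper of Kamalutdinov and Tetenov \cite{KT}. They build a desired coincidence into a family of systems and remove all other intersections by their General Position Theorem, which is a relative of the transversality method \cite{PS}. We use a measure version of that argument twice. For part 3 we force many pieces to coincide, and use general position to keep all other pieces far enough apart for the maps to be smooth. For part 1 the parameter is the point $x$ itself, and general position makes all the points $S_u(x)$ distant from each other.

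The entropy argument which completes part 1 rests on Hochman's inverse theorem and follows the scheme of \cite{Ho,HS,BHR}. The idea of using Taylor polynomials whose degree depends on the separation rate is Rapaport's \cite{Ra}. The markers of Section \ref{constr} are a variant of the familiar way to obtain an open dense set which every orbit visits rarely.

\subsection{Some preliminaries.}

We write $r=k+\gamma$, where $k\ge1$ is an integer and $0<\gamma\le1$. The class $C^r$ consists of the functions whose $k$-th derivative is $\gamma$-H\"older. For integer $r$ it is slightly wider than the usual one. This does not affect part 3, where $r$ may be increased a little.

For $u=u_1\ldots u_n\in I^n$ put $S_u=S_{u_1}\circ\dots\circ S_{u_n}$ and $J_u=S_u(J)$. By $\sa$ we denote the shift on $I^\infty$, and by $\pi:I^\infty\to K$ the index map. Logarithms are to the base 2.

The {\em conformal dimension} $s$ is the zero of the pressure $\lim\frac1n\log\sum_{u\in I^n}\|S_u'\|^s$. A positive probability vector $p$ gives the {\em self-conformal measure} $\mu=\pi(p^{\mathbb N})$ and the numbers
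$$h=-\sum p_i\log p_i,\qquad \chi=-\sum p_i\int\log|S_i'|\,d\mu .$$
The measure $\mu$ is exact dimensional \cite[Theorem 2.8]{FH}. The following facts are standard, see \cite[Chapter 14]{BSS}. One always has $\dim\mu\le\min\{1,h/\chi\}$ and $\dim_HK\le\min\{1,s\}$. The sums $\sum_{u\in I^n}\|S_u'\|^s$ stay between two positive constants. Finally, {\em bounded distortion} holds:
\begin{equation}\label{bd}
|S_u'(x)/S_u'(y)-1|\le C|x-y|^{\min\{1,r-1\}}\qquad\text{for all $u$ and all } x,y\in J .
\end{equation}
In particular $|J_u|\le CR^{n}$ for $u\in I^n$. Since $\|f\circ S_i\|_{C^r}\le C\|f\|_{C^r}$, there is also a constant $C_1$ such that $\|S_u\|_{C^r}\le C_1^{n}$ for $u\in I^n$, $n\ge1$.

If $K$ is not a point, then there is $\beta>0$ such that
\begin{equation}\label{frost}
\mu(E)\le C|E|^\beta\quad\text{for every interval }E .
\end{equation}
Indeed, take two words of the same length $n$ whose intervals $J_u$ are disjoint. A short interval misses one of them. So $F(y)=\sup_{|E|\le y}\mu(E)$ satisfies $F(y)\le(1-\min p_i^n)F(Cy)$ for small $y$, and iteration gives (\ref{frost}).

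\medskip
{\bf Remark.} In \cite{Ra} the maximum in $\Delta_n$ is taken over $J$. For analytic systems with $\#K>1$ this defines the same class of exponentially separated systems. Indeed, the functions $f=S_u-S_v$ are holomorphic and uniformly bounded in a fixed neighbourhood of $J$, and $K$ has positive capacity by (\ref{frost}). So the two constants theorem gives $\max_J|f|\le C\max_K|f|^\theta$ with $\theta>0$. Thus Theorem \ref{main} contains the theorem of \cite{Ra}. For smooth systems the maximum must be taken over $K$, since two smooth maps may agree on $K$ and differ elsewhere.

\subsection{The construction.}\label{constr}

Here we define the family from which the system of part 3 will be chosen. Let $\kappa>r$ and $\ep>0$. Choose, in this order:
\begin{itemize}
\item an integer $q\ge1$ and a number $\kappa'$ with $(1+\eta)^2r<\kappa'<\kappa$, where $\eta=1/q$;
\item a number $0<\rho\le2^{-10q}$ with $2/\log(1/\rho)<\ep$;
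\item an integer $N\ge2$ with $\log(N+1)/\log(1/\rho)>1/\ep$;
\item an integer $M\ge1$ with $(N+1)^{q/M}\le2$.
\end{itemize}
Let $I=\{0,1,\dots,N\}$. Put $\bar0=0$ and $\bar i=1$ for $i\ne0$. The sequence $\bar\om=\bar\om_1\bar\om_2\ldots$ will be called the {\em skeleton} of $\om\in I^\infty$.

For $\ell\ge1$ put $z(\ell)=\lfloor\ell/q\rfloor+M$ and $b(\ell)=\ell+z(\ell)+1$. Define $e_\ell(\om)=1$ if
$$\bar\om_\ell\,\bar\om_{\ell+1}\ldots\bar\om_{b(\ell)}=1\,0^{z(\ell)}\,1 ,$$
and $e_\ell(\om)=0$ otherwise. A block $10^z1$ with $z\ge M$ is called a {\em marker}.

There is $C_r\ge1$ with the following property. For any two compact sets at distance at least $d\in(0,1]$ there is $g\in C^\infty(\rr)$, $0\le g\le1$, which equals 1 near the first set and 0 near the second one, and has $\|g\|_{C^r}\le C_rd^{-r}$. (Mollify the indicator of the $d/2$-neighbourhood of the first set.) Put
$$d_\ell=\rho^{(1+\eta)b(\ell)+2},\qquad a_\ell=a\rho^{\kappa'\ell}.$$
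Since $b(\ell)\le(1+\eta)\ell+M+1$ and $\kappa'>(1+\eta)^2r$, we can choose $a>0$ so small that
\begin{equation}\label{small}
4NC_r\sum_{\ell\ge1}a_\ell d_\ell^{-r}\le\rho .
\end{equation}
In particular $4N\sum a_\ell\rho^{-b(\ell)}\le1$.

The parameter space is $D=[1,2]^{\mathbb N}$ with the product Lebesgue measure $\nu$. For $t\in D$ define
\begin{equation}\label{pi}
\Phi_t(\om)=\sum_{\ell\ge1}t_\ell a_\ell e_\ell(\om),\qquad
\pi_t(\om)=\sum_{i\ge1}\rho^{i-1}\bigl(\bar\om_i+\om_i\Phi_t(\sa^i\om)\bigr),
\end{equation}
and let $K_t=\pi_t(I^\infty)$. The map $\pi_t$ is continuous, $K_t\subset[0,2]$, and
\begin{equation}\label{rec}
\pi_t(i\om)=\rho\,\pi_t(\om)+\bar i+i\,\Phi_t(\om).
\end{equation}

Thus the letters $1,\dots,N$ act in the same way unless a suitable marker lies ahead. This is the forced coincidence. We need a value of $t$ for which $\Phi_t(\om)$ is a $C^r$ function of the point $\pi_t(\om)$. Then (\ref{rec}) will define a smooth system.

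\subsection{General position estimates.}

The next statement is a measure version of the General Position Theorem of \cite{KT}. Condition (a) takes the place of the H\"older condition there, and condition (b) takes the place of the inverse Lipschitz condition in the parameter.

\begin{lem}\label{gp}
Let $(D,\nu)$ be a probability space, $L$ a set, $y,y'\ge0$, and let $\Psi:D\times L\to\rr$ be measurable in the first variable. Suppose that\\
{\bf (a)} $L$ splits into at most $Q$ classes, and $|\Psi(t,x)-\Psi(t,x')|\le y'$ for all $t$ whenever $x,x'$ belong to one class;\\
{\bf (b)} $\nu\{t:|\Psi(t,x)|\le y+y'\}\le\theta$ for each $x\in L$.\\
Then, for $t$ outside a set of measure at most $Q\theta$, we have $|\Psi(t,x)|>y$ for all $x\in L$.
\end{lem}

\prf Pick one element in each class and remove the corresponding sets from (b). \vse

We now check these conditions for the family (\ref{pi}). Given $n$, call a position $i\ge1$ {\em active} for $\om$ if $e_\ell(\sa^i\om)=1$ for some $\ell$ with $i+b(\ell)\le n$. The active positions are determined by $\bar\om_1\ldots\bar\om_n$. The {\em $n$-pattern} of $\om$ consists of this word and of the letters $\om_i$ at the active positions.

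\begin{lem}\label{pattern}
There are at most $4^n$ different $n$-patterns. If $\om,\om'$ have the same $n$-pattern, then $|\pi_t(\om)-\pi_t(\om')|\le3\rho^n$ for all $t\in D$.
\end{lem}

\prf The word $\bar\om_1\ldots\bar\om_n$ contains at most $n/M$ markers. A marker $10^z1$ makes at most $q$ positions active, because $z(\ell)=z$ for at most $q$ values of $\ell$, and $\ell$ then determines $i$. So there are at most $2^n(N+1)^{qn/M}\le4^n$ patterns.

In (\ref{pi}) the pattern determines the terms $\rho^{i-1}\bar\om_i$ with $i\le n$, and the terms $\rho^{i-1}\om_it_\ell a_\ell e_\ell(\sa^i\om)$ with $i+b(\ell)\le n$. The remaining terms are non-negative, and their sum is at most
$$2\rho^n+\sum_\ell 2Na_\ell\cdot2\rho^{n-b(\ell)}\le3\rho^n .$$
\vse

\begin{lem}\label{trans}
Let the skeletons of $\om,\om'$ first differ at the position $j$, and let $y\le\rho^{j-1}/4$. Then
$$\nu\{t:|\pi_t(\om)-\pi_t(\om')|\le y\}\le32\,j\,y\,\rho^{1-j}.$$
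\end{lem}

\prf By (\ref{pi}),
$$\pi_t(\om)-\pi_t(\om')=B_0+\sum_{\ell\ge1}t_\ell B_\ell ,$$
where the coefficients do not depend on $t$, $|B_0|\ge\rho^{j-1}/2$, and $|B_\ell|\le2Na_\ell\le\rho^{\ell+2}$.

If the set in question is not empty, then $\sum_{\ell\ge1}|B_\ell|\ge\rho^{j-1}/8$. The terms with $\ell>j$ contribute at most $\rho^{j-1}/16$. Hence $|B_\ell|\ge\rho^{j-1}/(16j)$ for some $1\le\ell\le j$. It remains to integrate first in $t_\ell$. \vse

\subsection{Applying general position to the construction.}

\begin{lem}\label{good}
There is $t\in D$ such that $|\pi_t(\om)-\pi_t(\om')|\ge\rho^{(1+\eta)j+2}$ for every $j$ and all $\om,\om'$ whose skeletons first differ at the position $j$.
\end{lem}

\prf Fix $j$ and put $n=\lceil(1+\eta)j\rceil+1$, so that $(1+\eta)j+1\le n\le(1+\eta)j+2$. Let $L$ be the set of pairs in question, split according to their $n$-patterns, and let $\Psi=\pi_t(\om)-\pi_t(\om')$.

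By Lemmas \ref{pattern} and \ref{trans}, Lemma \ref{gp} applies with $y=\rho^n$, $y'=6\rho^n$, $Q=16^n$ and $\theta=224j\rho^{n+1-j}$. As $\rho^\eta\le2^{-10}$, the excluded set has measure at most
$$16^{2j+2}\cdot224\,j\,\rho^{\eta j+2}\le2^{16}\rho^2\,j\,4^{-j}.$$
The sum of these numbers over $j\ge1$ is less than 1. \vse

From now on $t$ is fixed as in Lemma \ref{good}. The function $e_\ell$ depends only on the first $b(\ell)$ symbols of the skeleton. So the compact sets $\pi_t\{e_\ell=1\}$ and $\pi_t\{e_\ell=0\}$ are at distance at least $d_\ell$. Take the functions $g_\ell$ for these pairs of sets as in Section \ref{constr}, and put
$$\varphi=\sum_{\ell\ge1}t_\ell a_\ell g_\ell,\qquad S_i(x)=\rho x+\bar i+i\,\varphi(x),\quad i\in I .$$

By (\ref{small}) the series converges in $C^r$ and $N\|\varphi\|_{C^r}\le\rho/2$. Hence the maps $S_i$ send $J=[0,2]$ into itself and $\rho/2\le S_i'\le3\rho/2$. Since $\varphi\circ\pi_t=\Phi_t$, formula (\ref{rec}) shows that $K=K_t$ is the attractor and $\pi=\pi_t$ is the index map.

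Each $g_\ell$ is locally constant near $K$, so $S_i'=\rho$ on $K$. Therefore $R=\rho$, and by (\ref{bd})
\begin{equation}\label{s}
s=\log(N+1)/\log(1/\rho)>1/\ep .
\end{equation}

\begin{lem}\label{sep}
For this system $\Delta_n\ge\rho^{\kappa n}$ for all large $n$.
\end{lem}

\prf Let $u\ne v\in I^n$. For $\tau\in I^\infty$ put
$$f(\tau)=S_u(\pi(\tau))-S_v(\pi(\tau))=\pi(u\tau)-\pi(v\tau).$$
If $u,v$ have different skeletons, then $|f|\ge\rho^{(1+\eta)n+2}$ by Lemma \ref{good}. Otherwise
$$f(\tau)=\sum_{i\le n}\rho^{i-1}(u_i-v_i)\,\Phi_t(\sa^i(u\tau)).$$

Let $j$ be the last position with $u_j\ne v_j$. Choose $0\le c<q$ so that $\ell=n+c+1-j$ satisfies $\ell\equiv-1\pmod q$, and take
$$\tau=0^c\,1\,0^{z(\ell)}\,1\,0^\infty,\qquad \tau'=0^c\,1\,0^\infty .$$
The skeleton of $u\tau$ has the same markers as that of $u\tau'$, and one more, which starts at the position $j+\ell$. The new marker changes $\Phi_t(\sa^i(u\tau))$ only if $z(j+\ell-i)=z(\ell)$. By the choice of $\ell$ this fails for $i<j$, while for $i>j$ we have $u_i=v_i$. Consequently
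$$|f(\tau)-f(\tau')|=\rho^{j-1}|u_j-v_j|\,t_\ell a_\ell\ge a\rho^{j-1+\kappa'(n+q-j)}\ge a\rho^{\kappa'(n+q)} .$$
Thus $\Delta_n\ge\min\{\rho^{(1+\eta)n+2},\frac a2\rho^{\kappa'(n+q)}\}$, and $1+\eta<\kappa'<\kappa$. \vse

\subsection{Most points are in general position if $r>\kappa$.}

In this section and the next one, $\eS$ is any system satisfying the assumptions of part 1, and $\mu$ is a self-conformal measure with positive weights. Since some $\Delta_n$ is positive, $K$ is not a point.

\begin{lem}\label{poly}
Let $P\ne0$ be a polynomial of degree at most $k$, let $E$ be a compact interval, and let $\|P\|=\max_E|P|$. For $0<\theta<1$, the set $\{x\in E:|P(x)|\le\theta\|P\|\}$ is covered by $k$ intervals of length $y=(2(k+1)\theta)^{1/k}|E|$.
\end{lem}

\prf Otherwise this set contains $k+1$ points at mutual distances greater than $y$. Lagrange interpolation at these points gives
$$\|P\|\le(k+1)\,\theta\|P\|\,(|E|/y)^k=\|P\|/2,$$
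which is impossible. \vse

\begin{lem}\label{typ}
There is an integer $A$ such that, along some sequence $n\to\infty$,
$$\mu\{x:\ |S_u(x)-S_v(x)|>2^{-An}\text{ for all }u\ne v\in I^n\}\to1 .$$
\end{lem}

\prf With $\beta$ from (\ref{frost}), choose $b$ so that $(\#I)^2\,2^{-b\beta/k}<1$. Since $r>\kappa$, we can then choose an integer $c\ge1$ so that
\begin{equation}\label{choice}
C_1\,2^b\,R^{(r-\kappa)c-\kappa}<1 .
\end{equation}
Take a large $n_0$ with $\Delta_{n_0}\ge R^{\kappa n_0}$. Put $n=\lfloor n_0/(c+1)\rfloor$ and $m=n_0-n$, so that $m\ge cn$. Put also $y=R^{\kappa n_0}$ and $\theta=2^{-bn}$.

Let $u\ne v\in I^n$, $f=S_u-S_v$, and $w\in I^m$. The words $uw$ and $vw$ are distinct and have length $n_0$. Hence $\max_{J_w}|f|\ge y$, and this holds for {\em every} $w$.

Let $P$ be the Taylor polynomial of $f$ of degree $k$ at an endpoint of $J_w$. By (\ref{choice}), for large $n_0$,
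$$\max_{J_w}|f-P|\le C\,C_1^nR^{rm}\le\theta y/4 .$$
So $\max_{J_w}|P|\ge y/2$, and at any point of $J_w$ where $|f|\le\theta y/4$ we have $|P|\le\theta\max_{J_w}|P|$.

By Lemma \ref{poly} and (\ref{bd}), the preimage of the set of these points under $S_w$ is covered by $k$ intervals of length $C\theta^{1/k}$. By (\ref{frost}) it has $\mu$-measure at most $C\theta^{\beta/k}$. Summing over $w$ with the weights $p_{w_1}\cdots p_{w_m}$, we get
$$\mu\{|f|\le\theta y/4\}\le C\theta^{\beta/k}.$$

Now apply Lemma \ref{gp} to the parameter space $(J,\mu)$, with each pair $(u,v)$ forming its own class. The excluded set has measure at most $C(\#I)^{2n}2^{-bn\beta/k}$, which tends to 0. Finally, $n_0<(c+1)(n+1)$, so $\theta y/4\ge2^{-An}$ for an integer $A$ independent of $n$. \vse

\subsection{Entropy estimates.}

For a real random variable $X$, let $H_j(X\,|\,\xi)$ be the Shannon entropy of $\lfloor2^jX\rfloor$ conditioned on $\xi$. Put
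$$H_{j,\ell}(X\,|\,\xi)=H_{j+\ell}(X\,|\,\xi)-H_j(X\,|\,\xi)\in[0,\ell].$$
This is itself a conditional entropy, so it does not increase under further conditioning. The quantity $H_j(X\,|\,\xi)$ changes by $O(1)$ if $X$ is perturbed by $O(2^{-j})$, or is replaced by its image under a map which depends on $\xi$ and has bounded bi-Lipschitz constant. It equals $O(1)$ if, given $\xi$, the variable $X$ lies in an interval of length $O(2^{-j})$.

Let $Y$ have distribution $\mu$, and let $\alpha=\dim\mu$. By exact dimensionality and \cite{Yo}, $H_j(Y)=\alpha j+o(j)$.

We use Hochman's inverse theorem \cite[Theorem 2.7]{Ho} in the following form. It is obtained from the original one by averaging the entropies of the components of each level.

\begin{thm}\label{inv}
For every $\ep'>0$ and every integer $q\ge1$ there is $\delta>0$ such that the following holds for all large $\ell$. Let $Z,T\in[0,1]$ be independent, and let $H_\ell(Z+T)<H_\ell(Z)+\delta\ell$. Then, for all but $\ep'\ell$ indices $i\in\{1,\dots,\ell\}$, either $H_{i,q}(Z)\ge(1-2\ep')q$ or $H_{i,q}(T)\le2\ep'q$.
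\end{thm}

\begin{lem}\label{grow}
Let $\alpha<1$, $L\ge1$ and $\ep>0$. There is $\delta\in(0,1)$ such that, for all large $\ell$, every $L$-bi-Lipschitz map $g:J\to\rr$ and every $T\in[0,1)$ independent of $Y$,
$$H_\ell(T+g(Y))\ge H_\ell(Y)+\delta\bigl(H_\ell(T)-\ep\ell\bigr)-O(1).$$
The term $O(1)$ depends only on $L$ and the system.
\end{lem}

\prf Put $Z=g(Y)$. If $H_\ell(T)\le\ep\ell$, the claim follows by conditioning on $T$. So let $H_\ell(T)>\ep\ell$. Translating $Z$ and dividing both variables by a fixed power of 2, we may assume that $Z,T\in[0,1]$ and $H_\ell(T)>\ep\ell/2$. Since $H_\ell(Z)=H_\ell(Y)+O(1)$, it suffices to prove that $H_\ell(Z+T)\ge H_\ell(Z)+\delta\ell$.

For $i\ge1$, condition on the shortest prefix $w$ of the random address of $Y$ with $|J_w|\le2^{-i}$. Then $2^iZ$ is the image of a copy of $Y$ under a map whose bi-Lipschitz constant is bounded, by (\ref{bd}). Hence $H_{i,q}(Z)\ge H_q(Y)-O(1)$.

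Fix a small $\ep'>0$. Choose $q$ so that $H_{i,q}(Z)\ge(\alpha-\ep')q$ for all $i$, and take $\delta$ from Theorem \ref{inv}. For large $\ell$,
$$\sum_{i=1}^\ell H_{i,q}(Z)=qH_\ell(Z)+O(q^2)\le(\alpha+\ep')q\ell .$$
So at most $2\ep'\ell/(1-\alpha-\ep')$ indices satisfy $H_{i,q}(Z)\ge(1-2\ep')q$. If the required inequality failed, Theorem \ref{inv} would give
$$qH_\ell(T)-O(q^2)\le\sum_{i=1}^\ell H_{i,q}(T)\le\Bigl(\frac{2\ep'}{1-\alpha-\ep'}+3\ep'\Bigr)q\ell .$$
For small $\ep'$ and large $\ell$ this contradicts $H_\ell(T)>\ep\ell/2$. \vse

\begin{lem}\label{ent}
If $\alpha<1$, then $h\le\alpha\chi$.
\end{lem}

\prf Let $n$ run through the sequence of Lemma \ref{typ}. Let $\om$ have distribution $p^{\mathbb N}$, and put
$$U=\om_1\ldots\om_n,\qquad \tau=\sa^n\om,\qquad X=\pi(\om)=S_U(\pi(\tau)).$$
By Lemma \ref{typ}, for all $\tau$ outside a set of probability $o(1)$ the value $\lfloor2^{An}X\rfloor$ determines $U$. Therefore
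\begin{equation}\label{low}
H_{An}(X\,|\,\tau)\ge hn-o(n).
\end{equation}
We shall bound the same quantity from above. Fix $\ep>0$. Take $\delta$ from Lemma \ref{grow}, for a constant $L$ which depends only on the system and appears below, and fix a large $\ell$. All terms $O(1)$ are independent of $\ell$ and $n$. The terms $o(n)$ refer to $n\to\infty$ with $\ep$ and $\ell$ fixed.

{\em Freezing the derivative.} Fix $x_0\in J$. By (\ref{bd}) there is $m$ such that each $S_u'$ varies by a factor at most $1+2^{-\ell}$ on each $J_w$, $w\in I^m$. Let $V=\tau_1\ldots\tau_m$. Let $\lambda$ be the number $S_U'(S_V(x_0))$ rounded to the form $\pm(1+2^{-\ell})^z$, $z\in\mathbb Z$, and put $\Lambda=(\lambda,V)$. Then
$$S_U'=\lambda\,(1+O(2^{-\ell}))\quad\text{on }J_V .$$
The number of values of $\Lambda$ grows at most linearly in $n$, so $H(\Lambda)=o(n)$. Given $\Lambda$, the variables $U$ and $\tau$ are still independent. By the ergodic theorem and (\ref{bd}), the event $G=\{|\lambda|\ge2^{-(\chi+\ep/2)n}\}$ has probability tending to 1.

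{\em One scale.} Put $j_0=\lceil(\chi+\ep)n\rceil$, and let $j\ge j_0$. Fix a value of $\Lambda$ for which $G$ holds. Let $W$ be the shortest prefix of $\tau$ with $|\lambda|\,|J_W|\le2^{-j}$. Since $2^{-j}/|\lambda|\le2^{-\ep n/2}$, the word $W$ extends $V$ when $n$ is large.

Given $W$, the point $Y'=\pi(\sa^{|W|}\tau)$ has distribution $\mu$ and is independent of $U$. By the mean value theorem,
$$X=T+Z+O(2^{-j-\ell}),$$
where
$$T=S_U(S_W(x_0)),\qquad Z=\lambda\bigl(S_W(Y')-S_W(x_0)\bigr).$$
By (\ref{bd}) and the minimality of $W$, we have $2^jZ=g(Y')$, where $g$ is determined by $(\Lambda,W)$ and is $L$-bi-Lipschitz with $L$ depending only on the system.

Condition on $W$ and on $\lfloor2^jT\rfloor$, and apply Lemma \ref{grow} to the fractional part of $2^jT$. For the fixed value of $\Lambda$ this gives
$$H_{j,\ell}(X)\ge H_\ell(Y)+\delta\bigl(H_{j,\ell}(T\,|\,W)-\ep\ell\bigr)-O(1).$$
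The law of $T$ given $\tau$ is the same as its law given $W$, and $Z$ is a function of $\tau$. Hence $H_{j,\ell}(T\,|\,W)=H_{j,\ell}(X\,|\,\tau)+O(1)$.

Now average over $\Lambda$. The complement of $G$ causes an error $O(\ell)\,\mathbb P(G^c)$, which is at most 1 for large $n$. If $\ell$ is large enough, then $H_\ell(Y)-O(1)\ge(\alpha-\delta\ep)\ell$. So for all large $n$ and all $j\ge j_0$,
\begin{equation}\label{scale}
H_{j,\ell}(X)\ge\alpha\ell+\delta\bigl(H_{j,\ell}(X\,|\,\Lambda,\tau)-2\ep\ell\bigr).
\end{equation}

{\em Summation.} Let $j_1=j_0+\ell\lceil An/\ell\rceil$, and add the inequalities (\ref{scale}) for $j=j_0,\,j_0+\ell,\,\dots,\,j_1-\ell$. As $X$ has distribution $\mu$, the left sides add up to $\alpha(j_1-j_0)+o(n)$. Therefore
$$H_{j_1}(X\,|\,\Lambda,\tau)\le H_{j_0}(X)+2\ep An+o(n)=\alpha(\chi+\ep)n+2\ep An+o(n).$$
On the other hand,
$$H_{j_1}(X\,|\,\Lambda,\tau)\ge H_{An}(X\,|\,\tau)-H(\Lambda).$$
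By (\ref{low}) we get $h\le\alpha\chi+\ep(\alpha+2A)$. The number $A$ does not depend on $\ep$, and the lemma follows. \vse

\subsection{Dimension calculation.}

\noindent{\bf Proof of Theorem \ref{main}:}

1. By Lemma \ref{ent}, $\dim\mu\ge\min\{1,h/\chi\}$. The opposite inequality always holds.

To pass to $K$, consider the system $\eS^m=\{S_u\}_{u\in I^m}$. It has the same attractor, and its largest ratio $R_m$ on $K$ is at most $R^m$. Appending a common letter to two words shows that the sequence $\Delta_n$ does not increase. Fix $\kappa<\kappa_1<r$. If $n_0$ is large, $\Delta_{n_0}\ge R^{\kappa n_0}$ and $n=\lfloor n_0/m\rfloor$, then
$$\Delta_{mn}\ge R^{\kappa n_0}\ge R^{\kappa_1mn}\ge R_m^{\kappa_1n}.$$
So the formula for measures applies to $\eS^m$.

Take the weights proportional to $\|S_u'\|^s$, $u\in I^m$. The normalizing sum stays between two positive constants. So by (\ref{bd}) the entropy and the Lyapunov exponent satisfy $h_m=s\chi_m+O(1)$, while $\chi_m\ge m\log(1/R)$. Hence
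$$\dim_HK\ge\min\{1,h_m/\chi_m\}\to\min\{1,s\}\qquad(m\to\infty),$$
and the opposite inequality always holds.

2. We may assume that the separation constant $c$ is less than 1. Write $c=R^\kappa$ and apply part 1 with any $r>\max\{1,\kappa\}$.

3. Take the system built after Lemma \ref{good}. It is of class $C^r$ and has $R=\rho$. By Lemma \ref{sep}, $\Delta_n\ge R^{\kappa n}$ for all large $n$, and by (\ref{s}), $s>1/\ep$. By Lemma \ref{pattern}, its attractor is covered by $4^n$ intervals of length $3\rho^n$ for every $n$. Therefore $\dim_HK\le2/\log(1/\rho)<\ep$. \vse

\end{document}
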